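\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\renewcommand{\O}{\Omega}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\Fz}{F^{0\bar0}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Classical solutions of the Levi Monge--Amp\`ere equation]{Classical solutions of the Dirichlet problem\\ for the Levi Monge--Amp\`ere equation}
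\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation which prescribes the total Levi curvature of a graph in $\C^{n+1}$. It is fully nonlinear and nowhere elliptic. We prove that, in every dimension, the Dirichlet problem with smooth data on the base of a strictly pseudoconvex cylinder has a solution which is smooth in the interior, under natural upper bounds on the curvature. In particular the viscosity solution is classical. We first bound the Levi form on the boundary, complex points included, and then in the whole domain. We next prove an interior estimate of Evans--Krylov type, in which only the gradient and the Levi form are assumed to be bounded.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $x=(z,t)\in\C^n\times\R$, and identify $(x,y)$ with the point $(z,w)\in\C^{n+1}$, $w=t+iy$. To a real function $u(x)$ we associate the vector fields and the Levi matrix
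\[
Z_j=\p_{z_j}+a_j\p_t,\qquad a_j=-\frac{u_j}{u_t+i},\qquad L_{j\bar l}[u]=D^2u(Z_j,\bar Z_l).
\]
Here $u_j=\p u/\p z_j$, and the real Hessian $D^2u$ is extended as a complex bilinear form. The Levi Monge--Amp\`ere equation is
\begin{equation}\label{LMA}
\det L[u]=\Psi(x,u,Du):=\Big(\frac{k(x,u)}2\Big)^n\,\frac{(1+|Du|^2)^{(n+2)/2}}{1+u_t^2},\qquad L[u]>0 .
\end{equation}
Recall that the principal Levi curvatures of the boundary of $\{\varrho<0\}$ are the eigenvalues of $\p\bar\p\varrho/|\p\varrho|$ on the complex tangent space. We call their geometric mean the total Levi curvature; it is $1/R$ for a sphere of radius $R$. With $\varrho=u-y$, equation \eqref{LMA} says that the graph $\{y=u\}$ is strictly pseudoconvex and has total Levi curvature $k$. The equation sees second derivatives in only $2n$ of the $2n+1$ directions, and these directions depend on $Du$.

The Levi curvatures go back to Bedford and Gaveau \cite{BG}. Slodkowski and Tomassini \cite{ST1,ST2} and Da Lio and Montanari \cite{DM} solved the Dirichlet problem in the class of Lipschitz viscosity solutions. For $n=1$ the equation is quasilinear, and Citti, Lanconelli and Montanari \cite{CLM} proved that Lipschitz solutions are smooth. For $n\ge2$, Montanari and Lascialfari \cite{ML} proved that $C^{2,\alpha}$ solutions are smooth, while Guti\'errez, Lanconelli and Montanari \cite{GLM} found Lipschitz solutions which are not, with $k$ smooth and positive. Hence for $n\geq 2$ regularity cannot be a purely local matter. The regularity problem in higher dimension is the motivation of \cite{Mo}, where a Harnack inequality is proved for the Grushin type operators which arise under cylindrical symmetry.

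Our purpose is to prove that the solution of the Dirichlet problem is classical. This is the counterpart, for interior regularity, of the theorem of Caffarelli, Kohn, Nirenberg and Spruck \cite{CKNS} on the complex Monge--Amp\`ere equation.

\begin{theorem}[Dirichlet Problem]\label{main}
Let $\O\subset\C^n\times\R$ be a smooth domain contained in a ball of radius $R$. Assume that $\O\times\R\subset\C^{n+1}$ is strictly pseudoconvex, and let $k_{\p\O}$ be the total Levi curvature of its boundary. Let $k\in C^\infty(\overline\O\times\R)$ satisfy
\begin{equation}\label{H}
k>0,\qquad k_y\ge0,\qquad \sup k<1/R,\qquad k<k_{\p\O}\ \text{ on }\p\O\times\R .
\end{equation}
Then for every $\varphi\in C^\infty(\p\O)$ equation \eqref{LMA} has a solution
\[
u\in C^\infty(\O)\cap \operatorname{Lip}(\overline\O),\qquad u=\varphi\ \text{ on }\p\O .
\]
The principal Levi curvatures of its graph lie between two positive constants. Moreover, $u$ is the only viscosity solution in $C(\overline\O)$ with boundary values $\varphi$.
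\end{theorem}

The conditions \eqref{H} are of the kind used in \cite{DM}. We assume no symmetry, and nothing about the complex points of the boundary of the graph. These are the characteristic points of the problem. Even for the Kohn Laplacian smoothness can fail at such points \cite{Je}, and we do not claim smoothness up to $\p\O$. To our knowledge, for $n\ge2$ the existence of a classical solution for general data was open.

One of the ingredients is a local estimate.

\begin{theorem}[Interior Estimate]\label{interior}
Let $u$ be a smooth solution of \eqref{LMA} in the unit ball $B_1$, with $k$ smooth and positive, and let $|u|+|Du|+|L[u]|\le\Lambda$. Then all the derivatives of $u$ are bounded in $B_{1/2}$ by constants which depend only on their order, on $n$, $\Lambda$, and on bounds for $1/k$ and for the derivatives of $k$.
\end{theorem}

No modulus of continuity of $Du$ is assumed, so the fields $Z_j$ have merely bounded coefficients. Estimates of Krylov--Safonov type have recently been obtained for kinetic equations \cite{HZ,LMM}, where the vector fields are fixed and smooth. We use no subelliptic Harnack inequality. Instead we propagate the extreme values of $Du$ along complex tangential directions, in the manner of Bony \cite{Bo}, and we exploit the strict convexity of $\sqrt{1+u_t^2}$.

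For the global estimates we use an elliptic regularization which is itself a Levi Monge--Amp\`ere equation, with one more variable ranging in a small hyperbolic disc. This allows us to adapt the computation of Aubin \cite{Au} and Yau \cite{Ya}. The gradient estimate is related to that of B\l ocki \cite{Bl}. On the boundary we rescale according to the size of the angle between the boundary and the complex tangent space. We then use barriers in the spirit of \cite{CKNS}, and a device of Trudinger \cite{Tr}.

The paper is organized as follows. Section \ref{sreg} introduces the regularized equation. The gradient is estimated in Section \ref{sgrad}, and the Levi form in Sections \ref{sbdry} and \ref{sglob}. In Section \ref{sbox} we prove a structure theorem for the intrinsic boxes of a solution, and in Section \ref{snormal} the equicontinuity of the gradient. Section \ref{sfinal} contains the higher order estimates and the proofs of the two theorems.

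\section{The regularized equation}\label{sreg}

The indices $j,l$ run from $1$ to $n$, and $\alpha,\beta$ from $0$ to $n$. The letter $e$ denotes a real coordinate direction, and $p$ the gradient variable. We put $a=(a_1,\dots,a_n)$ and
\[
W^2=1+|Du|^2=(1+u_t^2)(1+4|a|^2).
\]
Since $Z_j(t-iu)=0$ and $Z_j(t+iu)=2a_j$, the complex tangent space of the graph is $\{dw=2a\cdot dz\}$. If $V=\xi\cdot\p_z+s\p_t$ with $(\xi,s)\in\C^{n+1}$, then $D^2\phi(V,\bar V)$ is the complex Hessian of $\phi(x)$, regarded as a function on $\C^{n+1}$, at the vector $(\xi,2s)$. Plurisubharmonicity of $\phi$ is understood in this sense.

For $\e\ge0$ set $Z_0=a_0\p_t$, with $a_0=-\e/(u_t+i)$, and consider the equation
\begin{equation}\label{eq}
\det A=\Psi(x,u,Du),\qquad A_{\alpha\bar\beta}:=D^2u(Z_\alpha,\bar Z_\beta)+\delta_{\alpha0}\delta_{\beta0},\qquad A>0 .
\end{equation}
It reduces to \eqref{LMA} for $\e=0$, and it is elliptic for $\e>0$. Differentiating the definition of $a_\alpha$ we get
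\begin{equation}\label{da}
\p_ea_\alpha=-\frac{Z_\alpha u_e}{u_t+i},\qquad \bar Z_la_j=-\frac{L_{j\bar l}}{u_t+i},\qquad [Z_j,\bar Z_l]=-\frac{2iL_{j\bar l}}{1+u_t^2}\,\p_t .
\end{equation}
Hence $\p_eA_{\alpha\bar\beta}=\cH_{\alpha\bar\beta}u_e$, where
\[
\cH_{\alpha\bar\beta}\phi=D^2\phi(Z_\alpha,\bar Z_\beta)-\frac{Z_\alpha\phi\,\bar Z_\beta u_t}{u_t+i}-\frac{Z_\alpha u_t\,\bar Z_\beta\phi}{u_t-i}.
\]
Let $F^{\alpha\bar\beta}$ be the inverse of $A$. For covectors we write $\langle\xi,\eta\rangle=F^{\alpha\bar\beta}\xi_\alpha\bar\eta_\beta$ and $\|\xi\|^2=\langle\xi,\xi\rangle$, while $|\xi|$ is the Euclidean norm. The columns $A_{\cdot\bar\beta}$ satisfy $\langle\xi,A_{\cdot\bar\beta}\rangle=\xi_\beta$. With $Z\phi=(Z_0\phi,\dots,Z_n\phi)$, define for real $\phi$
\[
\cP\phi=F^{\alpha\bar\beta}D^2\phi(Z_\alpha,\bar Z_\beta),\qquad \cP_0\phi=\cP\phi-D_p\log\Psi\cdot D\phi,
\]
\[
\cL\phi=F^{\alpha\bar\beta}\cH_{\alpha\bar\beta}\phi-D_p\log\Psi\cdot D\phi=\cP_0\phi-2\Re\frac{\langle Z\phi,Zu_t\rangle}{u_t+i}.
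\]
Then $\cL$ is the linearized operator, without its zero order term, and
\begin{equation}\label{lin}
\cL u_e=(\p_e+u_e\p_y)\log\Psi,\qquad \cP u=n+1-\Fz .
\end{equation}
We also put $\Gamma^2=\sum_e\|Zu_e\|^2$ and $\cF=\sum_e\|Zx_e\|^2$. Thus $\cF$ is the trace of the coefficients of $\cP$. If $Du$ is bounded, then $\sum_jF^{j\bar j}+\e^2\Fz\le C\cF$.

\begin{lemma}\label{alg}
Let $\mu\in\C^n$ and $\xi\in\C^{n+1}$. Let $B\ge0$ be Hermitian of order $n+1$, and let $B'=(B_{j\bar l})$. Then
\begin{gather}
\frac{(\Fz-1)^2}{\Fz}\le\e^2\Big\|\frac{Zu_t}{u_t-i}+\sum_j\mu_jA_{\cdot\bar j}\Big\|^2,\qquad A_{0\bar0}+\Fz-2\le\e^2\Gamma^2,\label{F00}\\
F^{\alpha\bar\beta}B_{\alpha\bar\beta}\ge(n+1-\Fz)\,(\det B'/\Psi)^{1/n},\label{AG1}\\
1+|\xi|^2\le\Psi\,(\tr F+\|\xi\|^2)^{n+1}.\label{AG2}
\end{gather}
\end{lemma}

\begin{proof}
We have $A_{\alpha\bar0}-\delta_{\alpha0}=\bar a_0Z_\alpha u_t$. Therefore $-\e$ times the covector in \eqref{F00} equals $A_{\alpha\bar\beta}\bar\eta^\beta-\delta_{\alpha0}$, for a vector $\eta$ with $\eta^0=1$. Its squared norm is $A(\eta,\bar\eta)+\Fz-2$, and $A(\eta,\bar\eta)\ge1/\Fz$. This gives the first inequality, and the case $\mu=0$ gives the second. For \eqref{AG1}, add $s=(\det B'/\Psi)^{1/n}$ to the entry $B_{0\bar0}$. The new matrix has determinant at least $s\det B'$, and the arithmetic-geometric mean inequality applies. The same inequality for $I+\xi\otimes\bar\xi$ gives \eqref{AG2}.
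\end{proof}

We shall often change variables by
\begin{equation}\label{chart}
z=z_0+r\tilde z,\qquad w=h(z)+Nr^2\tilde w,
\end{equation}
with $h$ holomorphic. The graph of $u$ becomes the graph of a function $\tilde u$. With $\tilde\e=\e/(Nr)$ we have
\begin{equation}\label{scal}
\begin{gathered}
\tilde Z_\alpha=rZ_\alpha,\qquad \tilde u_{\tilde t}=u_t,\qquad 2a=h'+2Nr\tilde a,\\
A_{\alpha\bar\beta}=N\,D^2\tilde u(\tilde Z_\alpha,\bar{\tilde Z}_\beta)+\delta_{\alpha0}\delta_{\beta0}.
\end{gathered}
\end{equation}
Indeed, $L$ is the Levi form of the defining function $u-y$, and the other entries of $A$ are expressed through $Z_ju_t$ and $u_{tt}$. The right hand side becomes
\begin{equation}\label{Psi}
\tilde\Psi=(k/2)^n\,(1+\tilde u_{\tilde t}^2)^{n/2}\,\big(1+|h'+2Nr\tilde a|^2\big)^{1+n/2}.
\end{equation}

\begin{lemma}\label{elliptic}
Suppose that $\e$, $1/\e$, $u$, $Du$, $A$ and $A^{-1}$ are bounded. Then the derivatives of a smooth solution of \eqref{eq} are bounded in the interior, and up to the boundary if the Dirichlet data are smooth. The same holds in the variables \eqref{chart}, for fixed $N$, if the derivatives of $\tilde\Psi$ are bounded.
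\end{lemma}

\begin{proof}
The bounded function $\tr A-1$ is a uniformly elliptic quasilinear operator applied to $u$. So $Du$ satisfies a H\"older estimate \cite[Theorems 13.6 and 13.7]{GT}. Following \cite{Wa}, write the equation as $\min_QQ^{\alpha\bar\beta}A_{\alpha\bar\beta}=(n+1)\Psi^{1/(n+1)}$, where $\det Q=1$ and $C^{-1}\le Q\le C$. This is a uniformly elliptic Bellman equation with H\"older coefficients. For such equations interior and global $C^{2,\gamma}$ estimates hold \cite{Sa}. The Schauder estimates do the rest.
\end{proof}

\section{The gradient estimate}\label{sgrad}

In Sections \ref{sgrad}--\ref{sglob} we assume the hypotheses of Theorem \ref{main}, with $\O\subset B_R(0)$ and $\varphi$ extended to $\overline\O$. The function $u\in C^\infty(\overline\O)$ solves \eqref{eq} with $u=\varphi$ on $\p\O$, and $\e>0$ is small. Constants do not depend on $\e$. They are uniform when the data stay bounded in $C^\infty$ and the strict inequalities in \eqref{H} hold uniformly, for $y$ in bounded sets.

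Fix a defining function $\rho(x)$ of $\O$ which is strictly plurisubharmonic on $\overline\O$. It is obtained as usual, by exponentiating a defining function and taking a regularized maximum with $\delta'|x|^2-\delta$.

\begin{lemma}\label{C0}
We have $|u-\varphi|\le C|\rho|$ in $\O$.
\end{lemma}

\begin{proof}
For large $K$ the function $K\rho-\varphi$ is strictly plurisubharmonic. Since $A_{1\bar1}>0$, the function $u-\varphi+K\rho$ has no interior maximum. This gives the upper bound.

Let $v$ be a fixed smooth function whose graph is strictly pseudoconvex, with total Levi curvature larger than $k(x,u(x))$ by a fixed amount. At an interior maximum of $v-u$ we would have $Dv=Du$ and $A[v]\le A[u]$, which is impossible for small $\e$. The choice $v=-\sqrt{R'^2-|x|^2}$, with $R<R'<1/\sup k$, gives $u\ge-C$. Next take $v=\varphi+K\rho$ in a thin collar of $\p\O$. As $K\to\infty$, the Levi curvatures of its graph tend to those of the level cylinders of $\rho$. By \eqref{H}, $v$ is an admissible choice for large $K$, and $v\le u$ on the boundary of the collar. So $v\le u$ in the collar.
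\end{proof}

The drift of $\cL$ contains second derivatives of $u$. In the next lemma it cancels exactly.

\begin{lemma}\label{cancel}
Let $f=\sum_jc_ju_j+c_0(u_t+i)$, with complex constants $c_\alpha$, and let $\chi$ be smooth and real. At an interior maximum of $\log|f|+\chi$,
\[
\frac{(\Fz-1)^2}{\e^2\Fz}+\cP_0\chi+2\Re\frac{\sum_jc_jZ_j\chi}{f}+\Re\frac{\cL f}f\le0 .
\]
\end{lemma}

\begin{proof}
Since $\sum c_j\p_{z_j}+c_0\p_t=\sum c_jZ_j+\frac f{u_t+i}\p_t$, we have
\[
q:=\frac{Z\bar f}{\bar f}=\frac{Zu_t}{u_t-i}+\sum_j\frac{\bar c_j}{\bar f}A_{\cdot\bar j}.
\]
At the maximum $Zf/f=-q-2Z\chi$, and so
\[
\cL\log|f|=\Re\frac{\cL f}f-\Re\Big\langle\frac{Zf}f,q\Big\rangle=\Re\frac{\cL f}f+\|q\|^2+2\Re\langle Z\chi,q\rangle .
\]
Moreover, $\cL\chi+2\Re\langle Z\chi,q\rangle=\cP_0\chi+2\Re\big(\sum c_jZ_j\chi/f\big)$. Now use \eqref{F00}.
\end{proof}

\begin{proposition}\label{grad}
There are $\Lambda$ and $\e_0>0$ such that, for $\e\le\e_0$, the bound $\max W\le2\Lambda$ implies $\max W\le\Lambda$.
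\end{proposition}

\begin{proof}
Let $\chi=\frac K2(|x|^2+u^2)$. By Lemma \ref{C0}, $W$ is bounded on $\p\O$. Suppose that $\log W+\chi$ has its maximum at an interior point $x_1$. Choose $c_0=u_t-i$ and $c_j=4\bar u_j$, evaluated at $x_1$. Then $|f|\le W(x_1)W$, with equality at $x_1$, so Lemma \ref{cancel} applies. At $x_1$, by \eqref{lin} and $k_y\ge0$,
\[
\Re\frac{\cL f}f=\frac{n(Du\cdot D_xk+k_y|Du|^2)}{kW^2}\ge-\frac{C_1}W .
\]
A direct computation gives
\[
2\Re\frac{\sum c_jZ_j\chi}f-D_p\log\Psi\cdot D\chi=-n\frac{Du\cdot D\chi}{W^2}\ge-nK\Big(\frac RW+u-\frac u{W^2}\Big).
\]
Apply \eqref{AG1} to $B_{\alpha\bar\beta}=\frac12D^2|x|^2(Z_\alpha,\bar Z_\beta)+Z_\alpha u\bar Z_\beta u$, for which $B'=\frac12(I+4a\otimes\bar a)$. We get $\cP\chi\ge K(n+1-\Fz)\big(\frac1{kW}+u\big)$. Altogether,
\[
\frac{(\Fz-1)^2}{\e^2\Fz}+\frac{nK}W\Big(\frac1k-R-\frac CW\Big)\le\frac{C_1}W+CK|\Fz-1| .
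\]
Fix $K$ with $nK(1/\sup k-R)\ge C_1+1$. The inequality gives first $|\Fz-1|\le C\e$, and then $W\le C+C\e W^2$ at $x_1$. If $W\le2\Lambda$ and $\e\le\Lambda^{-2}$, it follows that $\max W\le C_2$, with $C_2$ independent of $\Lambda$. Take $\Lambda=C_2$.
\end{proof}

From now until the end of Section \ref{sglob} we assume $W\le\Lambda$.

\section{The Levi form on the boundary}\label{sbdry}

Define a covector $d$, independent of $u$, by $d_0=-\e\rho_t$ and $d_j=(\varphi_t+i)\rho_j-\varphi_j\rho_t$. Then
\begin{equation}\label{d}
(u_t+i)Z_0\rho=d_0,\qquad (u_t+i)Z_j\rho=d_j+(u-\varphi)_t\rho_j-(u-\varphi)_j\rho_t .
\end{equation}
In particular $(u_t+i)Z\rho=d$ on $\p\O$. The complex points of the boundary of the graph are the common zeros of $d_1,\dots,d_n$. Note that $|Z\rho|\ge c\e$ wherever $|D\rho|\ge c$.

\begin{lemma}\label{near}
There is $r_0>0$ such that, if $x_0\in\p\O$ and $r=|d(x_0)|\le r_0$, then
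\[
|a(x)-a(x_0)|^2\le C\big(r^2+|\rho(x)|+|x-x_0|^2\big)\quad\text{in }\O .
\]
\end{lemma}

\begin{proof}
For small $r_0$ we have $|\rho_t|\ge c$ in a ball of fixed radius about $x_0$, and it is enough to work there. Let $\eta=r^2-\rho+c'|x-x_0|^2$, with $c'$ so small that $-\eta$ is strictly plurisubharmonic. Let
\[
f_j=u_j+a_j(x_0)(u_t+i)=(a_j(x_0)-a_j)(u_t+i).
\]
From $Z_j\rho=\rho_j+a_j\rho_t$ we get
\begin{equation}\label{Zeta}
Z_j\eta=(a_j(x_0)-a_j)\rho_t+O(\sqrt\eta).
\end{equation}
On $\p\O$ we have $|Z\eta|\le C\sqrt\eta$ by \eqref{d}, so $|f_j|/\sqrt\eta$ is bounded there. It is also bounded on the boundary of the ball.

Suppose that its maximum over $j$ and $x$ is larger than $1$ and is attained at an interior point. There $|Z_j\eta|\le C|f_j|$. Lemma \ref{cancel}, with $\chi=-\frac12\log\eta$, gives after multiplication by $\eta$
\[
\frac{\eta}{\e^2}\,\frac{(\Fz-1)^2}{\Fz}+c\cF+\frac{\|Z\eta\|^2}{2\eta}\le C .
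\]
Since $\eta\ge r^2\ge c\e^2$, we have $\tr F\le C$. Now \eqref{AG2} gives $|Z\eta|^2\le C\eta$, and \eqref{Zeta} concludes the proof.
\end{proof}

\begin{lemma}\label{margin}
There is $\delta>0$ such that $\cP_0\rho\ge\delta(1+\cP\rho)$ wherever $|\rho|\le\delta$, $|Z\rho|\le\delta$ and $\Fz\le1+\delta$.
\end{lemma}

\begin{proof}
Let $B'=(D^2\rho(Z_j,\bar Z_l))$. By \eqref{AG1} and compactness, it is enough to show that $n(\det B'/\Psi)^{1/n}>D_p\log\Psi\cdot D\rho$ when $\rho=0$ and $Z_1\rho=\dots=Z_n\rho=0$. In this case the graph and the cylinder have the same complex tangent space, $|D\rho|^2=\rho_t^2(1+4|a|^2)$, and $a$ is constant along the line $Du+\R\,D\rho$. The two sides are therefore
\[
n\,\frac{k_{\p\O}}k\,\frac{|\rho_t|}{\sqrt{1+u_t^2}}\qquad\text{and}\qquad n\,\frac{u_t\rho_t}{1+u_t^2},
\]
and the inequality follows from \eqref{H}.
\end{proof}

We now normalize the problem near a point $x_0\in\p\O$, with $r=|d(x_0)|$. If $r>r_0$ we change nothing. If $r\le r_0$ we use \eqref{chart} with $N=1$ and $h=w_0+2a(x_0)\cdot(z-z_0)$, where $(z_0,w_0)$ is the point of the graph over $x_0$. We transform $\varphi$ as we transform $u$, and we replace $\rho$ by $\rho/r^2$. The matrix $A$ is unchanged, and $d$ is divided by $r$. Dropping the tildes, in both cases we have the following properties in a ball of fixed radius about $x_0$.
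\begin{itemize}
\item[(a)] $\e$, $Du$, $\log\Psi$, $D\log\Psi$, and the derivatives of $\rho$ and $\varphi$ up to order four, are bounded. Moreover $|D\rho|\ge c$ and $|d|\ge c$.
\item[(b)] $D^2\rho(V,\bar V)\ge0$ and $D^2\rho(V,\bar V)+|V\rho|^2\ge c|V|^2$ for $V=\xi\cdot\p_z+s\p_t$.
\item[(c)] The conclusion of Lemma \ref{margin} holds wherever $|Z\rho|\le\delta$ and $\Fz\le1+\delta$.
\end{itemize}
In the rescaled case, the bound on $Du$ is Lemma \ref{near}. The bounds on $\rho$ and $\varphi$ hold because $Z\rho$ and $Z(u-\varphi)$ were $O(r)$ at $x_0$. For (b), note that $D^2\rho(V,\bar V)\ge c|\xi|^2$ and $|\rho_t|\ge c$. For (c), note that $\cP\rho$ and $\cP_0\rho$ are unchanged, while $|Z\rho|$ has increased.

\begin{lemma}[Boundary Barrier]\label{barrier}
In the normalized setting let $\omega=Yu+\phi$, where the real vector field $Y$ and the function $\phi$ are bounded in $C^2$. If $\omega\le0$ on $\p\O$ near $x_0$, in a ball of fixed radius, and $\omega(x_0)=0$, then the inner normal derivative of $\omega$ at $x_0$ is at most $C$.
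\end{lemma}

\begin{proof}
Let $Y_i$ be smooth real vector fields spanning the kernel of $D\rho$, and put
\[
q_i=Y_i(u-\varphi),\qquad \Xi=\sum q_i^2,\qquad G^2=\sum\|Zq_i\|^2+\Xi\,\Gamma^2 .
\]
By \eqref{d} and (a), we can decrease $\delta$ so that $\Xi\ge c$ outside the set $E=\{|Z\rho|>\delta\}$.

\smallskip\noindent
I STEP. At each point there is an index $m$ such that, for every $e$,
\begin{equation}\label{split}
Zu_e=\vartheta+bA_{\cdot\bar m},\qquad \|\vartheta\|\le C(G+\cF^{1/2}),\qquad |b|\le C\,1_E .
\end{equation}
Outside $E$ take $b=0$. In $E$ choose $m$ with $|Z_m\rho|\ge c\delta$. Write $e$ as $b\bar Z_m$ plus a combination of the $Y_i$, and note that $D^2u(Z,Y_i)-Zq_i$ has norm $O(\cF^{1/2})$. If $m=0$ there is the further term $-b\delta_{\alpha0}$. In that case $\e\ge c\delta$, so $\Fz\le C\cF$ and this term can be included in $\vartheta$. This proves \eqref{split}. It follows that, for every function $\psi$,
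\begin{equation}\label{pair}
|\langle Z\psi,Zu_e\rangle|\le C\|Z\psi\|(G+\cF^{1/2})+C\,1_E|D\psi| .
\end{equation}
For small $\e$ we have $m\ne0$, and \eqref{F00} gives
\begin{equation}\label{F00b}
(\Fz-1)^2/\Fz\le C\e^2(G^2+\cF).
\end{equation}

\noindent
II STEP. By \eqref{lin} and \eqref{pair}, $|\cL\omega|$ and $|\cL q_i|$ are at most $C(1+\cF+G\cF^{1/2})$. Put $\hat\omega=\omega+\Xi(1+\mu|Du|^2)$. Since $\cL|Du|^2\ge2\Gamma^2-C$, for a small constant $\mu>0$ the Cauchy inequality gives $\cL\hat\omega\ge cG^2-C(1+\cF)$. Now apply \eqref{pair} to $\psi=\hat\omega$. For large $K$ the function $v=e^{K\hat\omega}-1$ satisfies
\[
\cP_0v\ge cG^2-C(1+\cF)-C\,1_E|Dv| .
\]
Moreover $v\le0$ on $\p\O$ and $v(x_0)=0$.

\smallskip\noindent
III STEP. Let $\chi=\rho+\lambda\rho^2-c'|x-x_0|^2$, with $c'$ small and $\lambda\ge1$. Work in $\O'=\O\cap B_s(x_0)$, with $s$ so small that $\lambda|\rho|\le1/4$ there. Then $|D\chi|\le C$, and by (b)
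\[
\cP_0\chi\ge c\cF+\lambda\|Z\rho\|^2-C .
\]
For large $M$, depending on $s$, we have $v+M\chi\le0$ on $\p\O'$. At an interior maximum of $v+M\chi$ we have $|Dv|\le CM$, and therefore
\begin{equation}\label{atmax}
G^2+M\big(\cF+\lambda\|Z\rho\|^2\big)\le CM,
\end{equation}
with $C$ independent of $\lambda$ and $M$.

Suppose first that $\e\le\e_1$, with $\e_1=\e_1(M)$ so small that \eqref{F00b} and \eqref{atmax} give $\Fz\le1+\delta$. If the maximum point is in $E$, then \eqref{AG2} and \eqref{atmax} give $\lambda\delta^2\le C$. This is false for large $\lambda$. If it is not in $E$, then (b) and (c) give $\cP_0\chi\ge c(1+\cF)$, provided $c'$ is small. So $0\ge(cM-C)(1+\cF)$, which is false for large $M$. The constants are chosen in the order $c'$, $\lambda$, $s$, $M$, $\e_1$.

If $\e\ge\e_1$, then $|Z\rho|\ge c\e_1$. Repeat the argument with a smaller $\delta$, so that every point is in $E$. Now $\Fz\le C\cF$, and \eqref{AG2} and \eqref{atmax} are again incompatible for large $\lambda$.

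In all cases $v+M\chi\le0$ in $\O'$, with equality at $x_0$. Since $D\Xi(x_0)=0$, the lemma follows.
\end{proof}

\begin{theorem}\label{bdry}
We have $A\le C$ on $\p\O$.
\end{theorem}

\begin{proof}
Normalize at $x_0$ and let $\nu=D\rho/|D\rho|^2$. Lemma \ref{barrier}, with $\omega=\pm q_i$, bounds the mixed second derivatives of $u$ at $x_0$. The tangential ones are bounded by the boundary condition. Hence, at $x_0$,
\[
A=D^2u(\nu,\nu)\,Z\rho\otimes\overline{Z\rho}+O(1),\qquad |Z\rho|\ge c .
\]
Since $\det A$ is bounded, it suffices to bound $A$ from below on the space $\{\xi\cdot d=0\}$. Following \cite{Tr}, let $\mu$ be the minimum of $A(\xi,\bar\xi)$ over all boundary points and all unit vectors in this space. We may assume $\mu\le1/2$. Normalize at a point $x_0$ where it is attained, and extend the minimizing vector to a unit field $\xi(x)$, bounded in $C^2$, with $\xi\cdot d=0$.

Let $V=\xi^\alpha Z_\alpha$, with $Z_\alpha$ computed from $\varphi$ in place of $u$. Then $V\rho=0$. On $\p\O$ it follows that $V(u-\varphi)=0$, so $V$ coincides there with the same field computed from $u$. Thus on $\p\O$
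\[
\mu\le A(\xi,\bar\xi)=|\xi^0|^2+D^2\varphi(V,\bar V)+D^2\rho(V,\bar V)\,\nu(u-\varphi),
\]
with equality at $x_0$. As $\mu\le1/2$, we have $|V(x_0)|\ge c$, and so $D^2\rho(V,\bar V)\ge c$ at $x_0$ by (b). Apply Lemma \ref{barrier} to $\mu$ minus the last expression. We obtain $D^2u(\nu,\nu)\le C$ at $x_0$. Then $A(x_0)\le C$, and the equation gives $\mu\ge c$.
\end{proof}

\section{A maximum principle for the Levi form}\label{sglob}

The following identities hold for any smooth graph, in any dimension.

\begin{lemma}\label{commute}
At a point where $L$ is diagonal, with eigenvalues $\lambda_l$, we have
\[
\cH_{l\bar l}L_{j\bar j}=\cH_{j\bar j}L_{l\bar l},\qquad
Z_l\tr L=\sum_jZ_jL_{l\bar j}+\frac{\tr L-\lambda_l}{u_t-i}\,Z_lu_t .
\]
\end{lemma}

\begin{proof}
After a linear change $w\mapsto w-c\cdot z$, we may assume $a=0$ at the point. Put $\theta=-1/(u_t+i)$ and $b_j=u_{jt}$. At the point,
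\[
\p_la_j=\theta u_{jl},\qquad \p_{\bar l}a_j=\theta u_{j\bar l},\qquad \p_l\p_{\bar l}a_j=\theta u_{jl\bar l}+\theta^2(u_{jl}\bar b_l+u_{j\bar l}b_l).
\]
From $L_{j\bar m}=u_{j\bar m}+a_ju_{t\bar m}+\bar a_mu_{jt}+a_j\bar a_mu_{tt}$ we get
\[
\p_lL_{j\bar m}=u_{lj\bar m}+\theta u_{jl}\bar b_m+\bar\theta u_{l\bar m}b_j,
\]
which gives the second identity. Moreover $\cH_{l\bar l}\phi=\phi_{l\bar l}+2\Re(\theta\bar b_l\phi_l)$. For $j\ne l$ we have $u_{j\bar l}=0$, and therefore
\begin{multline*}
\cH_{l\bar l}L_{j\bar j}=u_{j\bar jl\bar l}+|\theta u_{jl}|^2u_{tt}\\
+2\Re\big[\theta u_{jl\bar l}\bar b_j+\theta u_{lj\bar j}\bar b_l+2\theta^2u_{jl}\bar b_j\bar b_l+\theta u_{jl}u_{t\bar j\bar l}\big].
\end{multline*}
This is symmetric in $j$ and $l$.
\end{proof}

\begin{theorem}\label{global}
We have $C^{-1}\le A\le C$ in $\overline\O$.
\end{theorem}

\begin{proof}
For $\zeta\in\C$ with $|\zeta|<\e$, let
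\[
g(\zeta)=-\e^2\log\frac{\e^2-|\zeta|^2}{|\e+\zeta|^2},\qquad \gamma(\zeta)=\Big(1-\frac{|\zeta|^2}{\e^2}\Big)^{-2}.
\]
Then $g_{\zeta\bar\zeta}=\gamma$, $|g_\zeta|^2=\e^2\gamma$ and $g_\zeta(0)=\e$. Let $\hat L$ be the Levi matrix of the function $u(z,t)+g(\zeta)$, where $\zeta$ is the variable of index $0$. It is obtained from $A$ by multiplying the row of index $0$ by $g_\zeta/\e$, and the column of index $0$ by the conjugate. So, with $T=\tr A$,
\[
\det\hat L=\gamma\Psi,\qquad \tr\hat L=T+(\gamma-1)A_{0\bar0}.
\]
At $\zeta=0$, and on functions independent of $\zeta$, the operators $Z_\alpha$ and $\cH_{\alpha\bar\beta}$ of the new graph are those of Section \ref{sreg}.

We compute at $\zeta=0$. Diagonalize $\hat L$ by a unitary change of $(\zeta,z)$, and put $Q=\sum_{\alpha,\beta,\sigma}|Z_\alpha\hat L_{\beta\bar\sigma}|^2/(\lambda_\beta\lambda_\sigma)$. By Lemma \ref{commute},
\[
F^{\alpha\bar\beta}\cH_{\alpha\bar\beta}\tr\hat L=\sum_\alpha\cH_{\alpha\bar\alpha}\log(\gamma\Psi)+Q .
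\]
We have $\sum\cH_{\alpha\bar\alpha}u_e=\p_eT$, $|Zu_e|^2\le T\Gamma^2$ and $T\ge c$. Hence
\[
\sum_\alpha\cH_{\alpha\bar\alpha}\log\Psi\ge D_p\log\Psi\cdot DT-CT(1+\Gamma^2).
\]
Since $\gamma=1+2|\zeta|^2/\e^2+O(|\zeta|^4)$, we obtain, in the original basis,
\[
\cL T\ge Q-\frac2{\e^2}\big(\Fz A_{0\bar0}-1\big)-CT(1+\Gamma^2).
\]
If $\alpha,\beta>0$ and $\alpha\beta\ge1$, then $\alpha\beta-1\le\max\{1,\alpha\}(\alpha+\beta-2)$. So by \eqref{F00} the middle term is at least $-CT\Gamma^2$. The second identity of Lemma \ref{commute} and the Cauchy--Schwarz inequality give $\|ZT\|\le(TQ)^{1/2}+T\Gamma$. Therefore
\[
\cL\log T\ge-2\Gamma\|Z\log T\|-C(1+\Gamma^2).
\]
Let $\psi=e^{K|Du|^2}$, so that $\cL\psi\ge K\psi(2\Gamma^2-C)+\|Z\psi\|^2/\psi$. At an interior maximum of $\log T+\psi$ we have $Z\log T=-Z\psi$, and so
\[
0\ge\psi\big((2K-1)\Gamma^2-CK\big)-C(1+\Gamma^2).
\]
For large $K$ this bounds $\Gamma$. Now $A_{j\bar j}=\|A_{\cdot\bar j}\|^2\le C\Gamma^2$, and $A_{0\bar0}\le2+\e^2\Gamma^2$. So $T\le C$ at the maximum. Together with Theorem \ref{bdry} this bounds $A$ from above, and the equation bounds it from below.
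\end{proof}

\section{Propagation of maxima and intrinsic boxes}\label{sbox}

The rest of the analysis is local. We need a class of equations which is stable under \eqref{chart}.

\begin{definition}
A family of smooth functions on an open set $O$ is \emph{uniform} if each member solves an equation $\det A=\Psi(x,u,Du)$, where
\[
A_{\alpha\bar\beta}=N\,D^2u(Z_\alpha,\bar Z_\beta)+\delta_{\alpha0}\delta_{\beta0}>0,\qquad N\ge1,\quad 0\le\e\le1,
\]
and if $u$, $Du$, $A$, $A^{-1}$ and $D\log\Psi$ are bounded by a common constant. The numbers $N,\e$ and the function $\Psi$ may depend on the member.
\end{definition}

For such a family we put $\cP_0=\cP-N^{-1}D_p\log\Psi\cdot D$. Then $\cP_0u$ is bounded, the norms $\|\cdot\|$ and $|\cdot|$ are equivalent, and
\begin{equation}\label{lin2}
\cP_0u_e=2\Re\frac{\langle Zu_e,Zu_t\rangle}{u_t+i}+\frac1N(\p_e+u_e\p_y)\log\Psi .
\end{equation}

Let $u_m$ be a uniform sequence converging to $u$. From now on $m$ is a sequence index, and $a^m$ denotes the vector $a$ of $u_m$. Let $V_m$ be smooth functions such that $V_m\le o(1)$ and $\cP_0V_m\ge-o(1)$ uniformly. We call a sequence of points $x_m\to x\in O$, possibly defined along a subsequence, \emph{extremal} if $V_m(x_m)\to0$. The corresponding points $(x,u(x))$ form a relatively closed subset $S$ of the graph of $u$.

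\begin{lemma}[Propagation]\label{prop}
Assume that there is a continuous function $a$ such that $a^m(x_m)\to a(x)$ along every extremal sequence.
\begin{itemize}
\item[i)] Let $\Phi$ be smooth on $\C^{n+1}$, and let $\Phi|_S$ have a local maximum at $P=(x,u(x))$. Then $d\Phi(P)$ vanishes on $H_P=\{dw=2a(x)\cdot dz\}$. Moreover, along some extremal sequence $x_m\to x$,
\[
\limsup\cP_0\big[\Phi(\cdot,u_m)\big](x_m)\le0,\qquad \limsup\cP_0V_m(x_m)\le0 .
\]
\item[ii)] If $(z,w)\in S$ lies over $x$ and $z'$ is near $z$, there is $(z',w')\in S$ with
\[
w'=w+2a(x)\cdot(z'-z)+o(|z'-z|),
\]
locally uniformly on $S$. If $a$ is constant there is no error term.
\end{itemize}
\end{lemma}

\begin{proof}
i) We may assume that $\Phi(P)=0$ and, after subtracting $|\cdot-P|^4$, that the maximum is strict. Put $\Phi_m=\Phi(\cdot,u_m)$, and let $x_m'\to x$ be extremal. Choose $\sigma_m\to0^+$ so slowly that $V_m(x'_m)$ and the negative part of $\cP_0V_m$ are $o(\sigma_m)$, as is the positive part of $V_m$. Let $x_m$ maximize $V_m+\sigma_m\Phi_m$ on a small closed ball about $x$. The maximum is at least $-o(\sigma_m)$. Hence $V_m(x_m)\to0$ and $\liminf\Phi_m(x_m)\ge0$, which forces $x_m\to x$. At $x_m$ we have $\cP_0V_m+\sigma_m\cP_0\Phi_m\le0$, and both inequalities follow.

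Apply the first one to $e^{K\Phi}$. It gives $K|(\p_{z_j}+2a_j\p_w)\Phi(P)|^2\le C$, with $C$ independent of $K$. So $d\Phi(P)$ vanishes on $H_P$.

ii) Let $P(s)=(z,w)+s\,(z'-z,\,2a(x)\cdot(z'-z))$, and let $Q\in S$ be a nearest point to $P(s)$. By i), $P(s)-Q$ is orthogonal to $H_Q$. So the upper derivative of $\operatorname{dist}(P(s),S)$ is at most $2|a(Q)-a(x)|\,|z'-z|$. It follows that $\operatorname{dist}(P(1),S)=o(|z'-z|)$, and that the distance is zero if $a$ is constant. Repeat the construction from the nearest point to $P(1)$, and so on. The points obtained converge geometrically to a point of $S$ over $z'$.
\end{proof}

We shall select scales as follows. Let $u_m$ be uniform, and fix $x_0\in O$ and a sequence $r_i\downarrow0$. Pass to a subsequence along which, for every $i$, the images under $Du_m$ of $B(x_0,r_i^{1/2})$ and of $B(x_0,r_i^3)$ converge in the Hausdorff distance. As $i\to\infty$, the two limits decrease to the same compact set $\cK$. After passing to any subsequence which increases fast enough, and relabeling it, we have
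\begin{equation}\label{K}
Du_m\big(B(x_0,r_m^{1/2})\big)\to\cK,\qquad Du_m\big(B(x_0,r_m^{3})\big)\to\cK .
\end{equation}
The set $\cK$ contains the limit points of $Du_m(x_m)$ whenever $x_m\to x_0$.

\begin{proposition}\label{acont}
In a uniform family the functions $a$ are locally equicontinuous.
\end{proposition}

\begin{proof}
Regard $a$ as a function of $p$. Its level sets are straight lines. We must show that it is constant on every set $\cK$ as in \eqref{K}.

Let $\Theta(p)$ be smooth and uniformly convex. By \eqref{lin2},
\[
\cP_0\Theta(Du)\ge c\Gamma^2-C\Gamma\,\|Z\Theta(Du)\|-C,
\]
so $\cP_0e^{K\Theta(Du)}\ge-C$ for large $K$. Suppose that $\Theta|_\cK$ has a unique maximum point $p_*$. The functions $(u_m(x_0+r_mx)-u_m(x_0))/r_m$ form a uniform sequence in $B_1$, with $N/r_m$ in place of $N$, and their operator is $r_m^2\cP_0$. We may assume that they converge to some $u$, independent of $\Theta$. Apply Lemma \ref{prop} to them, with $V_m=e^{K\Theta(Du_m)}-e^{K\Theta(p_*)}$. By \eqref{K} we have $0\in S$, and $a^m\to a(p_*)$ along extremal sequences. So near $0$ the graph of $u$ contains the hyperplane $w=2a(p_*)\cdot z$.

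A graph cannot contain two different complex hyperplanes through $0$, because the difference of their equations takes nonzero imaginary values. So all such points $p_*$ lie on one level line $\ell$ of $a$. If $\cK\not\subset\ell$, then for small $\delta$ the function $\operatorname{dist}(p,\ell)^2+2\delta|p|^2$ has a maximum point $p_1\notin\ell$ on $\cK$. After subtracting $\delta|p-p_1|^2$ it is still uniformly convex, and $p_1$ is its only maximum point. This is a contradiction.
\end{proof}

From now on we consider smooth solutions of \eqref{eq} in $B_1$, with
\begin{equation}\label{class}
0\le\e\le1,\qquad |u|+|Du|+|A|\le\Lambda,
\end{equation}
where $1/k$ and the derivatives of $k$ satisfy fixed bounds. They form a uniform family. Let $\cC_s=\{|z|<s,\ |t|<s\}$.

\begin{definition}
Let $Nr\le\Lambda$, and let $(z_0,w_0)$ be the point of the graph over $x_0$. A \emph{chart of size $r$} at $x_0$ is a change of variables \eqref{chart}, with $h$ holomorphic for $|z-z_0|<r$, such that
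\[
h(z_0)=w_0,\qquad |h'|\le2\Lambda,\qquad |2\tilde a|\le1\ \text{ in }\cC_1 .
\]
\end{definition}

A chart describes a box of dimensions $r\times Nr^2$ around a complex hypersurface. The box lies in $B(x_0,Cr)$, and the points of $B(x_0,r^3)$ have coordinates $O(r)$ in the chart. By \eqref{scal}, \eqref{Psi} and the Cauchy estimates, the functions $\tilde u$ with $\tilde\e\le1$ form a uniform family in $\cC_{3/4}$, with constants independent of $N$ and $r$.

We need two facts from complex analysis. The first is \cite[Theorem 4.1.25]{Ho}. If an open set $X$ is not pseudoconvex, then there are $P\in\p X$ and a smooth $q$ with $q(P)=0$ and $dq(P)\ne0$, such that $\{q<0\}\subset X$ near $P$ and the Levi form of $\{q=0\}$ has a negative eigenvalue at $P$. The second is due to Chirka \cite{Ch}, and to Shcherbina \cite{Sh} for $n=1$. If a continuous graph over a convex domain $O\subset\C^n\times\R$ divides $O\times\R$ into two pseudoconvex domains, then it is foliated by relatively closed complex hypersurfaces, which are holomorphic graphs.

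\begin{theorem}[Structure Theorem]\label{boxes}
There are $\theta\in(0,1)$ and $N\ge1/\theta$ such that, at every $x_0\in B_{7/8}$, there is a chart of each size $r=\theta^i\Lambda/N$, $i\ge0$, with $r\ge\theta\e$.
\end{theorem}

\begin{proof}
For $i=0$ take $h$ constant. We show that, for a suitable $\theta=\theta(\Lambda,n)$ and all large $N$, a chart of size $r\ge\e$ yields one of size $\theta r$. If this fails, it fails along a sequence with $N\to\infty$. Let $u_m$ be the rescaled functions. By Proposition \ref{acont} we may assume that $u_m\to u$ and $a^m\to a$ locally uniformly in $\cC_{3/4}$. Moreover $L[u_m]=O(1/N)$.

It follows that $L[\phi]\ge0$ when a smooth $\phi$ touches $u$ from above, and $L[\phi]\le0$ when it touches from below. By the first fact, both sides of the Lipschitz graph of $u$ are pseudoconvex. By the second, the graph is foliated by holomorphic graphs $w=\ell(z)$.

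Two points of the graph with the same $z$ satisfy
\begin{equation}\label{cone}
|\Im(w-w')|\le\Lambda|\Re(w-w')| .
\end{equation}
Lemma \ref{prop} ii), with $V_m=0$, shows that $(2a-\ell')\cdot\xi$ lies in this double cone for every $\xi\in\C^n$. So $\ell'=2a$ along each leaf, and $|\ell'|\le1$. As the leaves are closed, the leaf through a point $(z_1,t_1)\in\cC_{1/4}$ is defined for $|z-z_1|<1/4$.

Let $\ell$ be the leaf through the origin, and $\ell_1$ the leaf through the point over $(z,t)\in\cC_{1/16}$. By \eqref{cone} and the open mapping theorem, the harmonic function $\Re(\ell_1-\ell)$ does not change sign in the ball of radius $1/8$ about $z$. The gradient estimate for such functions gives
\[
|2a(z,t)-\ell'(z)|\le C(n)\,|t-\Re\ell(z)| .
\]
Choose $\theta<1/32$ with $C(n)\theta\le1/2$. For large $m$ we have $|2a^m-\ell'|\le\theta$ on the set $\{|z|\le\theta,\ |t-\Re\ell(z)|\le\theta^2\}$. So $h_1=h+Nr^2\ell((z-z_0)/r)$ defines a chart of size $\theta r$. Indeed, the bound $|h_1'|\le2\Lambda$ follows from \eqref{scal} and \eqref{class}. This is a contradiction.
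\end{proof}

The numbers $N$ and $\theta$ are now fixed.

\section{Continuity of the normal}\label{snormal}

\begin{theorem}\label{C1}
The gradients of the solutions satisfying \eqref{class} are locally equicontinuous in $B_{7/8}$.
\end{theorem}

\begin{proof}
Suppose that equicontinuity fails at $x_0$ along a sequence $u_m$. By Lemma \ref{elliptic} we may assume $\e_m\to0$. Let $r_m=\theta^m\Lambda/N$, and choose a subsequence such that \eqref{K} holds and $\e_m/r_m\to0$. The set $\cK$ is not a point, and $a$ is constant on it by Proposition \ref{acont}. Hence
\[
s^-:=\min_\cK p_t<\max_\cK p_t=:s^+ .
\]
Pass to the charts of size $r_m$ at $x_0$, and drop the tildes. Now $\e_m\to0$ for the rescaled parameters, and we may assume that $u_m\to u$ and $a^m\to a$ locally uniformly in $\cC_{3/4}$. By Proposition \ref{acont} and \eqref{scal}, the functions $h_m'$ tend to a constant. So by \eqref{Psi} the right hand sides converge, with their derivatives, to
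\[
\Psi_0(p_t)=c_0(1+p_t^2)^{n/2},\qquad c_0>0 .
\]
We shall show that $u$ is both a subsolution and a strict supersolution of the limit equation.

\smallskip\noindent
I STEP. If a smooth $\phi$ touches $u$ from above, then at the contact point
\begin{equation}\label{sub}
L[\phi]\ge cI,\qquad \det(NL[\phi])\ge\Psi_0(\phi_t).
\end{equation}
Indeed, we may assume that the contact is strict. Then $u_m-\phi$ has a maximum at a nearby point, where $A[\phi]\ge A[u_m]$, and $A[\phi]$ tends to $\operatorname{diag}(1,NL[\phi])$.

\smallskip\noindent
II STEP. The graph of $u$ contains no germ of holomorphic graph $w=\ell(z)$. Otherwise, since \eqref{sub} is invariant under $w\mapsto w-\ell(z)$, we may assume that $|u|\le\Lambda|t|$ near $0$. Let
\[
\phi=\sigma|z|^2+(\delta^2+4\Lambda^2t^2)^{1/2},\qquad 0<\delta\ll\sigma .
\]
Then $u-\phi$ has a local maximum at a point with $\sigma|z|^2+\Lambda|t|\le\delta$. There $|a(D\phi)|^2\le\sigma\delta$ and $\phi_{tt}\le C/\delta$, so $L[\phi]\le C\sigma$. For small $\sigma$ this contradicts \eqref{sub}.

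\smallskip\noindent
III STEP. For large $K$, \eqref{lin2} shows that $V_m^\pm=e^{\pm K\p_tu_m}-e^{\pm Ks^\pm}$ satisfies
\begin{equation}\label{V}
\cP_0V_m^\pm\ge c|Z\p_tu_m|^2-o(1).
\end{equation}
By \eqref{K}, Lemma \ref{prop} applies, and the two sets $S^\pm$ contain the origin. We claim that they contain the whole graph near the origin.

Let $S$ be either of them, identified with its projection to the $(z,t)$ space. By Lemma \ref{prop} ii), each fiber $\{z=z_1\}$ with $z_1$ small meets $S$ near the origin. Suppose that $(z_1,t_1)\notin S$, with $|t_1|<1/2$ and, say, with a point of $S$ below $t_1$ in this fiber. For $z$ near $z_1$ put
\[
\tau(z)=\max\{t<t_1:(z,t)\in S\},\qquad \ell(z)=\tau(z)+iu(z,\tau(z)).
\]
This is well defined by Lemma \ref{prop} ii), and because $S$ misses a neighborhood of $(z_1,t_1)$. The same lemma gives
\[
\tau(z')\ge\tau(z)+2\Re\big[a(z,\tau(z))\cdot(z'-z)\big]+o(|z'-z|).
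\]
Exchanging $z$ and $z'$, we see first that $\tau$ is Lipschitz, and then that equality holds. So $\ell(z')$ differs by $o(|z'-z|)$ from the number $w'$ given by the lemma. Thus $\ell$ is complex differentiable, which contradicts the II Step.

\smallskip\noindent
IV STEP. There is $\vartheta<1$ such that, if a smooth $\phi$ touches $u$ from below at a point $x$ near the origin, and $L[\phi]>0$ there, then
\begin{equation}\label{super}
\det(NL[\phi])\le\vartheta\,\Psi_0(\phi_t).
\end{equation}
Let $s$ be one of $s^\pm$, and apply Lemma \ref{prop} i) to $\Phi=\phi-y$. The vanishing of $d\Phi$ on $H_P$ means that $a(D\phi(x))=a(x)$. We also get an extremal sequence along which
\[
\p_tu_m\to s,\qquad \limsup\cP_0(\phi-u_m)\le0,\qquad Z\p_tu_m\to0,
\]
the last by \eqref{V}. Hence, along a subsequence, $A\to\operatorname{diag}(1,A')$ with $\det A'=\Psi_0(s)$, and $N\cP u_m\to n$. In the limit,
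\[
\tr\big(A'^{-1}NL[\phi]\big)\le n+\frac{ns}{1+s^2}(\phi_t-s)=n\,\frac{1+s\phi_t}{1+s^2}.
\]
So $1+s\phi_t>0$, and the arithmetic-geometric mean inequality gives
\[
\det(NL[\phi])\le\Psi_0(\phi_t)\cos^n(\arctan s-\arctan\phi_t).
\]
For one of the two choices of $s$, the angle is at least $\frac12(\arctan s^+-\arctan s^-)$ in absolute value. This proves \eqref{super}.

\smallskip\noindent
V STEP. For small $\delta$, maximize
\[
u(x)-u(x')-\frac{|x-x'|^2}{2\delta}-\sqrt\delta\,|x|^2
\]
near the origin. Since $u$ is Lipschitz, at the maximum $|x-x'|\le C\delta$ and $|x|^2\le C\sqrt\delta$. By \cite[Theorem 3.2]{CIL} there are limiting jets $(p,X)$ from above at $x$, and $(p',X')$ from below at $x'$, with $p-p'=2\sqrt\delta\,x$ and
\[
X(V,\bar V)-X'(V',\bar V')\le\frac3\delta|V-V'|^2+2\sqrt\delta\,|V|^2 .
\]
Let $V$ and $V'$ be the same combination of the $Z_j$, computed from $p$ and from $p'$. Since $|p-p'|^2\le C\delta^{3/2}$, the Levi matrices of the two jets satisfy $L\le L'+o(1)I$. This is incompatible with \eqref{sub} and \eqref{super}.
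\end{proof}

\section{Higher derivatives and the Dirichlet problem}\label{sfinal}

Let $U=(A,u_t)$. Let $Y^I$ denote a product of the fields $\Re Z_j$, $\Im Z_j$ and $\p_t$, and let $|I|$ be its length, with $\p_t$ counted twice. Put
\[
\cN(x)=\max_{1\le|I|\le8}|Y^IU(x)|^{1/|I|}.
\]
By \eqref{scal}, in a chart of size $r$ the corresponding quantity $\tilde\cN$ is comparable to $r\cN$.

\begin{lemma}\label{boot}
Consider a solution satisfying \eqref{class}, either in the original variables or in a chart with $\tilde\e\le1$. If $\cN$ is bounded in an open set, then all the derivatives of $u$ are locally bounded there.
\end{lemma}

\begin{proof}
By \eqref{da}, $\p_ta$ and $\p_{\bar z}a$ are smooth functions of $a$ and of the $Y^IU$ with $|I|\le1$. The system $(\p_{\bar z},\p_t)$ is elliptic, so $a$ is locally bounded in $C^{0,1/2}$. The Euclidean derivatives of $Y^IU$ are smooth functions of $a$ and of the $Y^JU$ with $|J|\le|I|+2$. Hence, if $a$ is bounded in $C^{i,1/2}$ with $i\le2$, then $Y^IU$ is bounded in $C^{i+1}$ for $|I|\le1$, and $a$ is bounded in $C^{i+1,1/2}$. This bounds $u$ in $C^4$.

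Assume now that $u$ is bounded in $C^l$, with $l\ge4$, and put $v=D^lu$ and $v'=D^{l+1}u$. Let $X$ be the system of the real and imaginary parts of the $Z_\alpha$. The linearized operator has the form $\cL=\sum c^{ij}X_iX_j+X_*$, where $(c^{ij})$ is uniformly positive definite and $X_*$ is a vector field. All the coefficients are smooth functions of the $2$-jet of $u$. A first derivative of the principal coefficients, applied to a function $\phi$, is $O(|XD\phi|)$. So differentiation of the equation gives
\[
|\cL v|\le C(1+|v'|),\qquad |\cL Xv|+|\cL v'|\le C(1+|v'|+|Xv'|).
\]
By the commutator formula in \eqref{da} and $L_{1\bar1}\ge c$, we also have $|v'|\le C(|Xv|+|XXv|)$. For a cutoff function $\eta$ it follows that
\begin{align*}
\cL(\eta^6|v'|^2)&\ge c\eta^6|Xv'|^2-C\eta^4|v'|^2-C,\\
\cL(\eta^4|Xv|^2)&\ge c\eta^4|v'|^2-C\eta^2|Xv|^2-C\eta^4|Xv||Xv'|-C,\\
\cL(\eta^2|v|^2)&\ge c\eta^2|Xv|^2-C\eta^2|v'|-C .
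\end{align*}
Choose first $K$ and then $K'$ large. The function $\eta^6|v'|^2+K\eta^4|Xv|^2+K'\eta^2|v|^2$ then has $\cL$ at least $\eta^4|v'|^2-C$. So it is bounded at its maximum, and $u$ is locally bounded in $C^{l+1}$.
\end{proof}

The next statement contains Theorem \ref{interior}, which is the case $\e=0$.

\begin{theorem}\label{Cinf}
The solutions of \eqref{eq} which satisfy \eqref{class} are bounded in $C^\infty(B_{1/2})$.
\end{theorem}

\begin{proof}
By Lemma \ref{boot} it suffices to bound $\cN(x)\operatorname{dist}(x,\p B_{3/4})$ in $B_{3/4}$. First note that $\e\cN\le C$ there. This follows from Lemma \ref{elliptic}, applied directly if $\e\ge\Lambda/N$, and in a chart of size $r\in[\theta\e,\e)$ if $0<\e<\Lambda/N$.

Suppose that the maximum of $\cN\operatorname{dist}(\cdot,\p B_{3/4})$ tends to infinity along a sequence $u_m$. Let $x_m$ be the maximum points, and put $\cN_m=\cN(x_m)$. Fix a large number $M$, and choose $r_m$ of the form $\theta^i\Lambda/N$ with $M\le r_m\cN_m\le M/\theta$. Then $r_m\to0$ and $r_m\ge\e_m$. So there is a chart of size $r_m$ at $x_m$. For large $m$ we have $\cN\le2\cN_m$ on its box, and hence
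\[
\tilde\cN\le CM\ \text{ in }\cC_1,\qquad \tilde\cN(0)\ge M/C .
\]
By Lemma \ref{boot}, a subsequence of $\tilde u_m$ converges smoothly in $\cC_{1/2}$. By Theorem \ref{C1}, the limit has constant $t$-derivative, so it equals $st+\phi(z)$. Moreover, as in Section \ref{snormal}, $\det(\phi_{j\bar l})$ is constant.

We have $|D\phi|\le C$ and $C^{-1}\le(\phi_{j\bar l})\le C$, with $C$ independent of $M$. By the Evans--Krylov theorem, in the form used in Lemma \ref{elliptic}, the derivatives of $\phi$ at $0$ are bounded independently of $M$. So is $\lim\tilde\cN(0)$. For large $M$ this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first solve \eqref{eq} for small $\e>0$. For a small fixed $\delta$, the function $u_0=\delta|x|^2$ solves \eqref{eq} with a function $k_0(x)$ in place of $k$. This function is comparable to $\delta$, and it is bounded in $C^\infty$ uniformly in $\e$. So the data
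\[
k_s=(1-s)k_0+sk,\qquad \varphi_s=(1-s)u_0+s\varphi,\qquad 0\le s\le1,
\]
satisfy \eqref{H} uniformly. Let $\Lambda$ be as in Proposition \ref{grad}. Consider the set of those $s$ for which the problem has a solution in $C^\infty(\overline\O)$ with $W\le\Lambda$. It contains $0$. It is open by Proposition \ref{grad} and the implicit function theorem, which applies because the linearized operator is uniformly elliptic and $\p_yk_s\ge0$. It is closed by Theorem \ref{global} and Lemma \ref{elliptic}. So it contains $1$.

The solutions $u^\e$ so obtained satisfy $W\le\Lambda$ and $C^{-1}\le A\le C$, uniformly in $\e$. By Theorem \ref{Cinf}, applied in small balls after a dilation, a subsequence converges uniformly on $\overline\O$ and in $C^\infty_{\rm loc}(\O)$. The limit $u$ is Lipschitz, equals $\varphi$ on $\p\O$, and solves \eqref{LMA} with $C^{-1}\le L[u]\le C$.

It remains to prove uniqueness. A continuous function $v$ is a viscosity solution if the following holds at contact points. Every smooth $\phi$ touching $v$ from above satisfies $L[\phi]\ge0$ and $\det L[\phi]\ge\Psi(x,v,D\phi)$. Every smooth $\phi$ touching $v$ from below, with $L[\phi]>0$, satisfies $\det L[\phi]\le\Psi(x,v,D\phi)$.

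Let $v=\varphi$ on $\p\O$, and suppose that $\max(v-u)>0$. The maximum points form a compact subset of $\O$. On a compact neighborhood of this set, the linearization $\cL$ at $u$ has smooth coefficients, and $\cL e^{\lambda\Re z_1}>0$ for large $\lambda$. So for small $\sigma>0$ the function $\phi=u-\sigma e^{\lambda\Re z_1}$ satisfies $L[\phi]>0$ and $\det L[\phi]<\Psi(x,u,D\phi)$ there. But $v-\phi$ has a local maximum in this neighborhood, at a point where $v>u$. Since $k_y\ge0$, this is a contradiction. In the same way, $u+\sigma e^{\lambda\Re z_1}$ excludes $\max(u-v)>0$.
\end{proof}

\end{document}
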